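\documentclass[leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\d{\partial}
\def\LL{\mathcal L}
\def\RR{\mathcal R}
\def\VV{\mathcal V_\alpha}
\def\OO{\mathcal O_\alpha}
\def\eps{\varepsilon}
\newcommand{\ii}{\mathrm{i}\mkern1mu}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Collapse in the Damped Zakharov System]{On the damping needed to arrest collapse in the two-dimensional Zakharov system}
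\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the two-dimensional Zakharov system with Landau damping. Langmuir waves of wave number $k$ are damped at a rate $\gamma(k)$, and ion sound waves at a rate proportional to $k$.
For nondecreasing rates $\gamma$ of subquadratic growth, we prove that all smooth solutions are global if and only if $\int_1^\infty\gamma(k)k^{-2}\,dk=\infty$.
A rate $\eta k^\beta$ thus arrests the collapse exactly when $\beta\geq1$, whatever the value of $\eta>0$ and the strength of the ion damping.
\newline
When the integral converges, we give an explicit open condition on the data which leads to blow-up at the self-similar rate, with concentration of mass at a point.
The Langmuir damping is treated as a forcing term whose total effect is small along the self-similar law. That law is obtained from an adiabatic invariant and from either the ion dissipation or a local virial identity, without constructing a blow-up profile.
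\end{abstract}

\maketitle

\section{Introduction}
This paper is concerned with the damped Zakharov system
\begin{equation}\label{eq:main}
\begin{cases}
\ii\d_tu+\Delta u+\ii\Gamma u=nu,\\
\d_tn+\nabla\cdot v=0,\\
\d_tv+2\nu|\nabla|v+\nabla(n+|u|^2)=0,\\
(u,n,v)(0)=(u_0,n_0,v_0),
\end{cases}
\end{equation}
where $(u,n,v):\R^+\times\R^2\to\C\times\R\times\R^2$, $\nu\geq0$, and $\Gamma=\gamma(|\nabla|)$ is the Fourier multiplier with symbol $\gamma(|\xi|)\geq0$. Eliminating $v$ gives
\begin{equation}\label{eq:wave}
\d_t^2n+2\nu|\nabla|\d_tn=\Delta(n+|u|^2).
\end{equation}
Our aim is to decide which dampings prevent the formation of singularities. The system, introduced in \cite{Za72} for $\gamma=\nu=0$, couples the envelope $u$ of a Langmuir wave to the density $n$ and the velocity $v$ of the ions in a plasma. The terms $\Gamma u$ and $\nu|\nabla|v$ model the Landau damping of the two kinds of waves. They are a standard part of simulations of strong Langmuir turbulence, see \cite{DRR90,Ro97}.

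The undamped system is known to collapse. Let $Q$ be the positive radial solution in $H^1(\R^2)$ of
\begin{equation}\label{eq:Q}
-\Delta Q+Q=Q^3,
\end{equation}
and set $M_c=\|Q\|_{L^2}^2$. Smooth solutions of mass less than $M_c$ are global \cite{AA84}. Above this mass, Glangetas and Merle \cite{GM94} found self-similar solutions concentrating at the scale $\lambda(t)\sim T-t$, and Merle \cite{Me96b} showed that the energy norm cannot blow up more slowly. He also proved that radial solutions of negative energy blow up in finite or infinite time \cite{Me96a}. Very recently, Liu \cite{Liu26} showed that this time is finite, Ghoul, Liu and Masmoudi \cite{GLM26} proved the stability of the Glangetas--Merle solutions with small parameter, and Yin \cite{Yin26} constructed asymptotically self-similar blow-up in dimension three. All these results concern the Hamiltonian case, about which we claim nothing new.

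In the physical picture, a collapse ends when Landau damping absorbs the trapped wave. In dimension $d=2,3$, a cavity of size $\lambda$ collapses in a time $\lambda^{d/2}$ and loses its mass in a time $1/\gamma(1/\lambda)$. One therefore expects the collapse to be arrested when $\gamma(k)$ grows faster than $k^{d/2}$, and to survive when it grows more slowly. This criterion is part of the lore of the plasma literature, where we recall it from \cite{DRR90}. The mathematical works on dissipative Zakharov systems that we know, such as \cite{Fl91,CS05}, deal with attractors in regimes where collapse does not occur. We know of no result that locates the threshold, and of no example of blow-up in the presence of Landau damping.

We settle this question in dimension two, including the borderline cases. We assume that $\gamma:[0,\infty)\to[0,\infty)$ is nondecreasing and that, for some $\theta\in[0,2)$ and $C_\gamma\geq1$,
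\begin{equation}\label{eq:hyp}
1+\gamma(rk)\leq C_\gamma r^\theta\big(1+\gamma(k)\big)\qquad\text{for all } r\geq1,\ k>0.
\end{equation}
We call a triple $(u,n,v)$ \emph{smooth} if it belongs to $H^m(\R^2)$ for every $m$, and \emph{radial} if $u$ and $n$ are radial and $v=v_r(|x|)x/|x|$. The energy space is $H^1\times L^2\times L^2$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\nu\geq0$ and let $\gamma$ be as above. If
\begin{equation}\label{eq:div}
\int_1^\infty\frac{\gamma(k)}{k^2}\,dk=\infty,
\end{equation}
then every solution to \eqref{eq:main} with smooth data is global and smooth. If instead
\begin{equation}\label{eq:conv}
\int_1^\infty\frac{\gamma(k)}{k^2}\,dk<\infty,
\end{equation}
then there are data in $C_c^\infty(\R^2)$ whose solution blows up in finite time.
\end{theorem}

For example, if $\gamma(k)=k(\log k)^{-p}$ for large $k$, then blow-up occurs exactly when $p>1$. Adding a short argument for $\beta\geq2$, we obtain the answer for all power laws.

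\begin{cor}\label{cor:power}
Let $\nu\geq0$ and $\gamma(k)=\eta k^\beta$, with $\eta>0$ and $\beta\geq0$. All solutions to \eqref{eq:main} with smooth data are global if and only if $\beta\geq1$.
\end{cor}

A description of the singular solutions is given in Theorem \ref{thm:BU} below. Integral conditions of the type \eqref{eq:div} are familiar from slightly supercritical fluid equations, see \cite{BMR14,DKSV14}.

The blow-up proof rests on the idea used by Antonelli and Shakarov \cite{AS23} for the supercritical NLS equation with nonlinear damping, and earlier by Darwich \cite{Da14} in the mass-critical case. Along a self-similar law, a weak enough damping is a forcing term which is small in terms of the scale. The changes in the quantities that are no longer conserved can then be integrated in time inside a bootstrap, and a large damping coefficient is compensated by starting at a small scale. In our setting $\lambda\sim T-t$, and the total effect of $\Gamma$ is $\int\gamma(1/\lambda)\,dt$. This is where \eqref{eq:conv} comes from.

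Two features of \eqref{eq:main} call for new arguments. First, the ion damping has the same scaling as the wave operator and $\nu$ is arbitrary, so it is not a perturbation and the Glangetas--Merle profiles are not approximate solutions. Second, \eqref{eq:main} is irreversible, so a solution cannot be built backwards from the singular time. We therefore work forward in time and use no profile at all. For $\nu>0$ it turns out that the ion damping helps the collapse, by driving the energy to $-\infty$.

We do not decide the corresponding problem on $\R^3$, where the expected threshold is $\beta=3/2$. Our singular solutions, extended trivially in the third variable, do give finite-energy blow-up on $\R^2\times\mathbb T$ under \eqref{eq:conv}.

\subsection{Singularity formation}
Let $-\omega(t)$ be the bottom of the spectrum of $-\Delta+n(t)$ and let $\psi(t)$ be the normalized ground state. We define the scale by $\lambda=\omega^{-1/2}$ and decompose
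\begin{equation}\label{eq:deco}
u(t)=a(t)\psi(t)+w(t),\qquad a(t)\in\C,\quad w(t)\perp\psi(t).
\end{equation}
The density changes on the time scale $\lambda$, while $u$ oscillates on the much shorter time scale $\lambda^2$. Hence the trapped mass $|a|^2$ is an adiabatic invariant and $w$ stays small. We take $|a|^2>M_c$. The ions could only be at rest if $n=-|a|^2\psi^2$, and by the uniqueness of $Q$ this forces $|a|^2=M_c$. So $v$ cannot be small on any time interval of length comparable to $\lambda$.

We insert this lower bound in the energy balance if $\nu>0$, and in a local virial identity if $\nu=0$. In both cases we find
\begin{equation}\label{eq:keyintro}
\int_s^t\lambda^{-2}\,dt'\lesssim\big(\lambda(s)^{-2}+\lambda(t)^{-2}\big)\max_{[s,t]}\lambda .
\end{equation}
This inequality prevents the cavity both from stalling and from bouncing back. It gives $\lambda\sim T-t$, which in turn shows that the effect of $\Gamma$ is small. The second half of Theorem \ref{thm:main} follows from the statement below.

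\begin{theorem}\label{thm:BU}
Let $\nu\geq0$, assume \eqref{eq:hyp} and \eqref{eq:conv}, and let $0<\alpha<M_c/4$. There are a constant $C$ and an open subset $\OO$ of the energy space, described in Definition \ref{def:O}, with the following properties. The set $\OO$ contains smooth radial data of every mass in $(M_c+2\alpha,2M_c-2\alpha)$. Let $(u_0,n_0,v_0)\in\OO$ be smooth, and radial if $\nu=0$. Then the solution to \eqref{eq:main} has a finite maximal time $T$, and for all $t\in[0,T)$,
\begin{equation*}
\frac{C^{-1}}{T-t}\leq\|\nabla u(t)\|_{L^2}\leq\frac{C}{T-t},\qquad
\frac{C^{-1}}{T-t}\leq\|n(t)\|_{L^2}\leq\frac{C}{T-t},\qquad
\|v(t)\|_{L^2}\leq\frac{C}{T-t}.
\end{equation*}
Moreover, there is $x_*\in\R^2$ such that, for all $t\in[0,T)$,
\begin{equation}\label{eq:conc}
\int_{|x-x_*|\leq C(T-t)}|u(t,x)|^2\,dx\geq M_c+\alpha.
\end{equation}
\end{theorem}

The mass $M_c$ cannot be lowered, see Remark \ref{rem:mass}. The first half of Theorem \ref{thm:main} is proved in Section \ref{sec:global}, where we show that doubling $\omega^{1/2}$ from the value $k$ costs a mass of order $\gamma(k)/k$.

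\section{Preliminaries}

We write $\|\cdot\|$ for the $L^2(\R^2)$ norm and $\langle f,h\rangle=\int f\bar h\,dx$. A dot denotes a derivative in $t$. We set
\begin{equation*}
g=1+\gamma,\qquad G=g(|\nabla|).
\end{equation*}
We use the sharp Gagliardo--Nirenberg inequality \cite{We83} and Agmon's inequality,
\begin{equation}\label{eq:GN}
\|f\|_{L^4}^4\leq\frac{2}{M_c}\|f\|^2\|\nabla f\|^2,\qquad \|f\|_{L^\infty}^2\leq C\|f\|\|\Delta f\|.
\end{equation}
Recall that $\|Q\|_{L^4}^4=2M_c$, and that every nonzero, nonnegative $H^1$ solution of \eqref{eq:Q} is a translate of $Q$ \cite{GNN81,Kw89}. The mass, the energy and the squared size of a solution are
\begin{gather*}
M=\|u\|^2,\qquad E=\|\nabla u\|^2+\int n|u|^2\,dx+\frac12\|n\|^2+\frac12\|v\|^2,\\
Y=\|\nabla u\|^2+\|n\|^2+\|v\|^2 .
\end{gather*}
A subscript $0$ on these quantities, and on $\omega,\lambda,w$, indicates the initial value. The following local theory is proved in Appendix A.

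\begin{prop}\label{prp:local}
Let $\nu\geq0$ and let $\gamma\geq0$ be measurable and polynomially bounded. For any smooth data, \eqref{eq:main} has a unique maximal solution, which belongs to $C^\infty([0,T_{max}),H^m)$ for every $m$. Radial data give radial solutions. If $T_{max}<\infty$, then $Y$ is unbounded on $[0,T_{max})$.
\end{prop}

Direct differentiation gives the balance laws
\begin{gather}
\dot M=-2\|\Gamma^{1/2}u\|^2,\label{eq:mass}\\
\dot E=-2\nu\||\nabla|^{1/2}v\|^2-2\|\Gamma^{1/2}\nabla u\|^2-2\Re\int n\,\bar u\,\Gamma u\,dx.\label{eq:energy}
\end{gather}
The last term has no sign, so the damping can increase the energy. The next lemma bounds this increase.

\begin{lem}\label{lem:energy}
Under \eqref{eq:hyp} we have
\begin{equation}\label{eq:dE}
\dot E+2\nu\||\nabla|^{1/2}v\|^2\leq C\big(1+\|G^{1/2}u\|^2\big)Y.
\end{equation}
Moreover, for any $\ell>0$ and $f\in H^1$,
\begin{equation}\label{eq:Gf}
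\|G^{1/2}f\|^2\leq C_\gamma\, g(1/\ell)\big(\|f\|^2+\ell^2\|\nabla f\|^2\big).
\end{equation}
\end{lem}

\begin{proof}
For $j\in\mathbb Z$ let $u_j$ be the Fourier projection of $u$ on $\{2^j\leq|\xi|<2^{j+1}\}$. Set $g_j=g(2^j)$, $p_j=g_j^{1/2}\|u_j\|$ and $q_j=2^jp_j$. Bernstein's inequality, applied to the factor of lower frequency, gives
\begin{equation*}
\|\bar u_j\,\Gamma u_l\|\leq C2^{\min(j,l)}g_l\|u_j\|\|u_l\|.
\end{equation*}
If $j\leq l$, then $g_l\leq C_\gamma2^{\theta(l-j)}g_j$, and the right-hand side is at most $C2^{-(1-\theta/2)(l-j)}p_jq_l$. If $j>l$, then $g_l\leq g_j$, and it is at most $C2^{-(j-l)}q_jp_l$. Since $\theta<2$, summation gives
\begin{equation*}
\|\bar u\,\Gamma u\|\leq C\|G^{1/2}u\|\|G^{1/2}\nabla u\|.
\end{equation*}
So the last term in \eqref{eq:energy} is at most $\|\nabla u\|^2+\|\Gamma^{1/2}\nabla u\|^2+C\|G^{1/2}u\|^2\|n\|^2$, which proves \eqref{eq:dE}. Estimate \eqref{eq:Gf} follows from $g(|\xi|)\leq C_\gamma g(1/\ell)\max(1,\ell|\xi|)^\theta$.
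\end{proof}

\subsection{The Ground State of the Cavity}
For real $V\in L^2(\R^2)$, let $\LL_V=-\Delta+V$. We recall some standard facts \cite[Chapters XII and XIII]{RS78}. The operator $\LL_V$ is self-adjoint on $H^2$, with essential spectrum $[0,\infty)$. The number $\omega(V)=-\inf\operatorname{spec}\LL_V\geq0$ depends continuously on $V\in L^2$. If $\omega(V)>0$, then $-\omega(V)$ is a simple eigenvalue with a positive eigenfunction $\psi_V$, normalized by $\|\psi_V\|=1$. We denote by $\RR_V$ the inverse of $\LL_V+\omega(V)$ on $\psi_V^\perp$, extended by $\RR_V\psi_V=0$. On the set $\{\omega(V)>0\}$, the objects $\omega(V)$, $\psi_V\in H^2$ and $\RR_V:L^2\to H^2$ depend smoothly on $V\in L^2$.

The first bound below goes back to Keller \cite{Ke61}. The second comes from the classical nodal domain argument of Krahn and Szeg\H{o}.

\begin{lem}\label{lem:spec}
We have $2M_c\,\omega(V)\leq\|V\|^2$. If $\omega(V)>0$, then
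\begin{equation}\label{eq:gap0}
\langle\LL_Vf,f\rangle\geq-\frac{\|V\|^2}{4M_c}\|f\|^2\qquad\text{for all } f\in H^1 \text{ with } f\perp\psi_V,
\end{equation}
and
\begin{equation}\label{eq:psiH2}
\|\nabla\psi_V\|\leq C\|V\|,\qquad\|\Delta\psi_V\|\leq C\|V\|^2.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:GN},
\begin{equation}\label{eq:keller}
\langle\LL_Vf,f\rangle\geq\|\nabla f\|^2-\sqrt{2/M_c}\,\|V\|\|f\|\|\nabla f\|\geq-\frac{\|V\|^2}{2M_c}\|f\|^2,
\end{equation}
which is the first claim. Suppose that the bottom $e$ of the spectrum on $\psi_V^\perp$ is negative. Then it is an eigenvalue with a real eigenfunction $f$, and $f$ changes sign because $\psi_V>0$. Testing the equation with the positive and negative parts of $f$ gives $\langle\LL_Vf_\pm,f_\pm\rangle=e\|f_\pm\|^2$. We apply \eqref{eq:keller} to $f_\pm$, with $V$ replaced by $V\mathbf 1_{\{\pm f>0\}}$, and add the results. This yields $2|e|\leq\|V\|^2/(2M_c)$, and \eqref{eq:gap0} follows.

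Finally, \eqref{eq:GN} gives $\|\nabla\psi_V\|^2\leq C\|V\|\|\nabla\psi_V\|$ and $\|\Delta\psi_V\|\leq\omega(V)+C\|V\|\|\Delta\psi_V\|^{1/2}$. These imply \eqref{eq:psiH2}.
\end{proof}

Along a solution we write $\omega,\psi,\LL,\RR$ for the objects associated with $V=n(t)$. When $\omega>0$, we set $\lambda=\omega^{-1/2}$ and $a=\langle u,\psi\rangle$, and we define $w$ by \eqref{eq:deco}.

\begin{lem}\label{lem:size}
There is a constant $C_M$, depending only on an upper bound for the mass, such that
\begin{equation}\label{eq:size}
\frac12\|n\|^2+\frac12\|v\|^2\leq E+M\omega,\qquad Y\leq C_M\big(\omega+\max(E,0)\big).
\end{equation}
Whenever $\omega>0$, we also have
\begin{equation}\label{eq:domega}
|\dot\omega|\leq CY^{3/2}.
\end{equation}
\end{lem}

\begin{proof}
The first inequality is $\langle\LL u,u\rangle\geq-M\omega$. By \eqref{eq:GN}, $\|\nabla u\|^2\leq E+CM^{1/2}\|n\|\|\nabla u\|$, and the second follows. Next, $\dot\omega=-\int\dot n\,\psi^2\,dx=-\int v\cdot\nabla(\psi^2)\,dx$. By \eqref{eq:GN} and \eqref{eq:psiH2},
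\begin{equation*}
\|\nabla(\psi^2)\|\leq2\|\psi\|_{L^4}\|\nabla\psi\|_{L^4}\leq C\|n\|^2 .\qedhere
\end{equation*}
\end{proof}

\subsection{Absence of Equilibria}
Fix $0<\alpha<M_c/4$. After rescaling, our densities will belong to the set
\begin{equation*}
\VV=\big\{V\in L^2(\R^2;\R):\ \omega(V)=1,\ \|V\|^2\leq4M_c-2\alpha\big\}.
\end{equation*}
For $V\in\VV$, estimate \eqref{eq:gap0} gives the uniform spectral gap
\begin{equation}\label{eq:gap}
\langle(\LL_V+1)f,f\rangle\geq\frac{\alpha}{2M_c}\big(\|f\|^2-|\langle f,\psi_V\rangle|^2\big),\qquad f\in H^1.
\end{equation}
So $\RR_V$ is uniformly bounded on $L^2$. From the equation for $h=\RR_Vf$ and $\|Vh\|\leq C\|h\|^{1/2}\|\Delta h\|^{1/2}$, it is uniformly bounded from $L^2$ to $H^2$. By duality and interpolation,
\begin{equation}\label{eq:res}
\|\RR_Vf\|_{H^{s+2}}\leq C\|f\|_{H^s},\qquad s\in\{-2,-1,0\},\quad V\in\VV.
\end{equation}

\begin{lem}\label{lem:compact}
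Let $V_j\in\VV$. Up to translations and a subsequence, $V_j\rightharpoonup V$ in $L^2$, and $\psi_{V_j}\to\psi$ strongly in $L^2$ and weakly in $H^2$, where $(\LL_V+1)\psi=0$.
\end{lem}

\begin{proof}
Write $\psi_j=\psi_{V_j}$. These functions are bounded in $H^2$, and $1\leq\|V_j\|\|\psi_j\|_{L^4}^2$. By Lions' lemma \cite{Li84}, a bounded sequence in $H^1$ which does not tend to zero in $L^4$ has, after translations, a subsequence with a nonzero weak limit. We may thus assume that $\psi_j\rightharpoonup\psi\neq0$ in $H^2$ and $V_j\rightharpoonup V$ in $L^2$. Local compactness gives $(\LL_V+1)\psi=0$. Since $\psi^2\in L^2$, we have $\langle(\LL_{V_j}+1)\psi,\psi\rangle\to0$. Passing to the limit in \eqref{eq:gap} with $f=\psi$ gives $\|\psi\|^2\leq\|\psi\|^4$. Hence $\|\psi\|=1$, and the convergence is strong in $L^2$.
\end{proof}

\begin{prop}\label{prp:force}
There is $\kappa=\kappa(\alpha)>0$ such that
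\begin{equation*}
\|\Delta(V+m\psi_V^2)\|_{H^{-4}}\geq\kappa\qquad\text{for all } V\in\VV,\ m\in[M_c+\alpha,2M_c].
\end{equation*}
\end{prop}

\begin{proof}
Otherwise the left-hand side tends to zero along a sequence $(V_j,m_j)$ with $m_j\to m$. With the limits given by Lemma \ref{lem:compact}, the function $V+m\psi^2\in L^2$ is harmonic, hence zero. Then $\sqrt m\,\psi$ is a nonzero, nonnegative solution of \eqref{eq:Q}, so it is a translate of $Q$. Since $\|\psi\|=1$, we get $m=M_c$, a contradiction.
\end{proof}

\section{Setting up the Bootstrap}

From here to the end of Section \ref{sec:boot}, we assume \eqref{eq:hyp} and \eqref{eq:conv}. The constants $C,c,C_1,\dots$ depend only on $\alpha$, $\nu$ and $\gamma$. We use four further parameters, chosen in the following order: $\delta$ small, $K$ large, $\eps$ small and $\lambda_*$ small. We always assume
\begin{equation*}
\delta\leq\min(\alpha,1/4),\qquad4\delta^2\leq\alpha,\qquad K>1,\qquad K\lambda_*\leq1.
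\end{equation*}

\begin{defin}\label{def:O}
The set $\OO$ consists of the triples $(u_0,n_0,v_0)$ in the energy space such that
\begin{equation}\label{eq:O}
M_c+2\alpha<M_0<2M_c-2\alpha,\qquad\omega_0>\lambda_*^{-2},\qquad E_0<-\alpha\omega_0,\qquad\|w_0\|<\delta.
\end{equation}
\end{defin}

This set is open, because all quantities in \eqref{eq:O} are continuous on the part of the energy space where $\omega_0>0$. Let $Q_\ell(x)=\ell^{-1}Q(x/\ell)$ with $\ell<\lambda_*$, and let $m\in(M_c+2\alpha,2M_c-2\alpha)$. The smooth radial triple
\begin{equation*}
\big(\sqrt{m/M_c}\;Q_\ell,\,-Q_\ell^2,\,0\big)
\end{equation*}
has $M_0=m$, $\omega_0=\ell^{-2}$, $w_0=0$ and $E_0=-(m-M_c)\omega_0$. It thus belongs to $\OO$. By density, $\OO$ also contains radial data in $C_c^\infty$.

Fix smooth data in $\OO$, radial if $\nu=0$. Let $[0,T_1)$, with $T_1\leq T_{max}$, be the largest interval on which $\omega>0$ and
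\begin{align}
&E(t)\leq\delta\,\omega(t),\label{eq:B1}\\
&\lambda(t)\leq K\min_{[0,t]}\lambda,\label{eq:B2}\\
&\int_0^tg(1/\lambda)\,dt'\leq\eps.\label{eq:B3}
\end{align}
By continuity $T_1>0$. Condition \eqref{eq:B2} says that the cavity does not bounce back, and \eqref{eq:B3} measures the accumulated effect of $\Gamma$. We will prove that the three bounds improve.

\begin{prop}\label{prp:boot}
The parameters can be chosen, depending only on $\alpha,\nu,\gamma$, so that $T_1<\infty$ and, for all $t\in[0,T_1)$,
\begin{equation}\label{eq:improved}
E(t)\leq\frac\delta2\,\omega(t),\qquad\lambda(t)\leq\frac K2\min_{[0,t]}\lambda,\qquad\int_0^tg(1/\lambda)\,dt'\leq\frac\eps2 .
\end{equation}
Moreover, $T_1-t\leq CK^3\lambda(t)$ on $[0,T_1)$.
\end{prop}

\section{Estimates on the Parameters}

All times in this section belong to $[0,T_1)$. By \eqref{eq:B2} we have $\lambda\leq K\lambda_*\leq1$.

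\begin{lem}\label{lem:basic}
The function $y\mapsto\lambda^2n(t,\lambda y)$, where $\lambda=\lambda(t)$, belongs to $\VV$. Moreover,
\begin{equation}\label{eq:basic}
Y\leq C\omega,\qquad|\dot\lambda|\leq C_1,
\end{equation}
and for $s\leq t$,
\begin{equation}\label{eq:Eint}
E(t)-E(s)+2\nu\int_s^t\||\nabla|^{1/2}v\|^2\,dt'\leq C_2\,\eps\max_{[0,t]}\omega .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:size} and \eqref{eq:B1}, $\lambda^2\|n\|^2\leq2(\delta+M_0)\leq4M_c-2\alpha$, which gives the first claim. Estimates \eqref{eq:basic} follow from Lemma \ref{lem:size}. By \eqref{eq:Gf} with $\ell=\lambda$, we have $1+\|G^{1/2}u\|^2\leq Cg(1/\lambda)$. We then integrate \eqref{eq:dE} and use \eqref{eq:B3}.
\end{proof}

From now on we require $C_2\eps K^2\leq\delta/2$. By \eqref{eq:B2}, this implies
\begin{equation}\label{eq:epsK}
C_2\,\eps\max_{[0,t]}\omega\leq\frac\delta2\,\omega(t).
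\end{equation}
We will use the scaling of the ion equations. For a fixed time $t$, set $\ell=\lambda(t)$ and
\begin{equation}\label{eq:scaling}
(\tilde u,\tilde\psi,\tilde n,\tilde v)(\sigma,y)=(\ell u,\ell\psi,\ell^2n,\ell^2v)(t+\ell\sigma,\ell y).
\end{equation}
Then $(\tilde u,\tilde n,\tilde v)$ satisfies \eqref{eq:wave} and the second equation of \eqref{eq:main}. The function $\tilde\psi(\sigma)$ is the ground state of $\LL_{\tilde n(\sigma)}$, and $\tilde n(0)\in\VV$.

\subsection{Adiabatic Invariance}
We follow the integration by parts in the adiabatic theorem of Kato \cite{Ka50}. See \cite{LRSS21} for its use in the Landau--Pekar equations, where the potential is also generated by the wave function. Define the real corrector
\begin{equation*}
\phi=\RR\dot\psi.
\end{equation*}
Since $\dot\psi\perp\psi$, we have $(\LL+\omega)\phi=\dot\psi$ and $\phi\perp\psi$.

\begin{lem}\label{lem:corr}
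We have
\begin{equation*}
\|\dot\psi\|\leq C\lambda^{-1},\qquad\|\phi\|+\lambda\|\nabla\phi\|\leq C\lambda,\qquad\|\dot\phi\|\leq C.
\end{equation*}
\end{lem}

\begin{proof}
We use \eqref{eq:scaling} and evaluate everything at $\sigma=0$. A prime denotes $\d_\sigma$. Let $\tilde\omega=\omega(\tilde n)$, $\tilde\RR=\RR_{\tilde n}$ and $\tilde\phi=\tilde\RR\tilde\psi'$, so that $\tilde\phi(\sigma,y)=\phi(t+\ell\sigma,\ell y)$. By \eqref{eq:basic}, the quantities $\|\tilde u\|_{H^1}$, $\|\tilde n\|$, $\|\tilde v\|$ and $|\tilde\omega'|$ are bounded. The ion equations then give
\begin{equation*}
\|\tilde n'\|_{H^{-1}}+\|\tilde n''\|_{H^{-2}}\leq C .
\end{equation*}
Differentiating the equations and the normalizations of $\tilde\psi$ and $\tilde\phi$, we find
\begin{align*}
\tilde\psi'&=-\tilde\RR(\tilde n'\tilde\psi),\\
\tilde\psi''&=-\tilde\RR\big(2(\tilde n'+\tilde\omega')\tilde\psi'+\tilde n''\tilde\psi\big)-\|\tilde\psi'\|^2\tilde\psi,\\
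\tilde\phi'&=\tilde\RR\big(\tilde\psi''-(\tilde n'+\tilde\omega')\tilde\phi\big)-\langle\tilde\phi,\tilde\psi'\rangle\tilde\psi .
\end{align*}
In dimension two, multiplication by a function in $H^2$ is bounded on $H^s$ for $|s|\leq2$. By duality, the product maps $H^{-1}\times H^1$ into $H^{-2}$. Using \eqref{eq:psiH2} and \eqref{eq:res}, we bound successively $\|\tilde\psi'\|_{H^1}$, $\|\tilde\phi\|_{H^2}$, $\|\tilde\psi''\|$ and $\|\tilde\phi'\|$. Scaling back proves the lemma.
\end{proof}

\begin{lem}\label{lem:adiab}
If $\eps$ and $K\lambda_*$ are small enough in terms of $\delta$, then
\begin{equation}\label{eq:adiab}
M_0-4\delta^2\leq|a(t)|^2\leq M_0,\qquad\|w(t)\|\leq2\delta .
\end{equation}
\end{lem}

\begin{proof}
Let $b=\langle u,\phi\rangle$. From $\dot u=-\ii\LL u-\Gamma u$, $\LL\psi=-\omega\psi$ and $\LL\phi=\dot\psi-\omega\phi$, we get
\begin{align*}
\dot a&=\ii\omega a+\langle u,\dot\psi\rangle-\langle\Gamma u,\psi\rangle,\\
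\dot b&=\ii\omega b-\ii\langle u,\dot\psi\rangle-\langle\Gamma u,\phi\rangle+\langle u,\dot\phi\rangle .
\end{align*}
The large term $\langle u,\dot\psi\rangle$ cancels in the equation for $z=a-\ii b$:
\begin{equation*}
\dot z-\ii\omega z=-\langle\Gamma u,\psi\rangle+\ii\langle\Gamma u,\phi\rangle-\ii\langle u,\dot\phi\rangle .
\end{equation*}
We use $|\langle\Gamma u,f\rangle|\leq\|G^{1/2}u\|\|G^{1/2}f\|$, estimate \eqref{eq:Gf} and Lemma \ref{lem:corr}. They bound the right-hand side by $Cg(1/\lambda)$. Thus $|z|$ varies by at most $C\eps$, by \eqref{eq:B3}. Since $|b|\leq C\lambda$, we conclude that
\begin{equation*}
|a(t)|^2\geq|a(0)|^2-C(\eps+K\lambda_*)\geq M_0-4\delta^2 .
\end{equation*}
The other bounds follow from $|a|^2+\|w\|^2=M\leq M_0$.
\end{proof}

\subsection{Lower Bound on the Ion Velocity}

\begin{lem}\label{lem:lower}
There is a constant $C_3$ such that, if $\delta$ is small enough, then for $s\leq t$ and $\mu\in\{0,\frac12\}$,
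\begin{equation}\label{eq:lower}
\int_s^t\lambda^{-2-2\mu}\,dt'\leq C_3\int_s^t\||\nabla|^\mu v\|^2\,dt'+C_3\lambda(t)^{-1-2\mu}.
\end{equation}
\end{lem}

\begin{proof}
Let $0<\tau\leq1/(2C_1)$. Consider first an interval $J=[t,t+\tau\ell]\subset[0,T_1)$, where $\ell=\lambda(t)$. By \eqref{eq:basic}, $\ell/2\leq\lambda\leq3\ell/2$ on $J$. We use the variables \eqref{eq:scaling} and set $m=|a(t)|^2$. By \eqref{eq:adiab}, $m\in[M_c+\alpha,2M_c]$. Hence Proposition \ref{prp:force} gives
\begin{equation*}
\|F\|_{H^{-4}}\geq\kappa,\qquad\text{where } F=\Delta\big(\tilde n(0)+m\tilde\psi(0)^2\big).
\end{equation*}
For $\sigma\in[0,\tau]$, estimates \eqref{eq:basic} and Lemma \ref{lem:corr} give
\begin{equation}\label{eq:slow}
\|\tilde n(\sigma)-\tilde n(0)\|_{H^{-1}}+\|\tilde\psi(\sigma)-\tilde\psi(0)\|\leq C\tau .
\end{equation}
Together with \eqref{eq:deco} and \eqref{eq:adiab}, this yields $\||\tilde u(\sigma)|^2-m\tilde\psi(0)^2\|_{L^1}\leq C(\delta+\tau)$. Since $L^1\subset H^{-2}$, equation \eqref{eq:wave} implies
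\begin{equation*}
\|\tilde n''+2\nu|\nabla|\tilde n'-F\|_{H^{-4}}\leq C(\delta+\tau)\qquad\text{on }[0,\tau].
\end{equation*}
We fix $\tau$ so that $C\tau\leq\min(\kappa,1)/4$, both here and in \eqref{eq:slow}, and we require $C\delta\leq\kappa/4$. Let $\chi\in C_c^\infty(0,\tau)$ be nonnegative with integral one. Averaging against $\chi$ and integrating by parts, we obtain
\begin{equation*}
\frac\kappa2\leq\Big\|\int_0^\tau\big(-\chi'\tilde n'+2\nu\chi|\nabla|\tilde n'\big)\,d\sigma\Big\|_{H^{-4}}\leq C\int_0^\tau\|\tilde n'\|_{H^{-1}}\,d\sigma .
\end{equation*}
Now $\|\tilde n'\|_{H^{-1}}=\|\nabla\cdot\tilde v\|_{H^{-1}}\leq\||\nabla|^\mu\tilde v\|$. By the Cauchy--Schwarz inequality and scaling,
\begin{equation*}
\int_J\||\nabla|^\mu v\|^2\,dt'\geq c\,\ell^{-1-2\mu}\geq c\int_J\lambda^{-2-2\mu}\,dt'.
\end{equation*}
A general interval $[s,t]$ is a finite union of consecutive intervals of this kind, followed by one incomplete interval. The latter contributes at most $C\lambda(t)^{-1-2\mu}$ to the left-hand side of \eqref{eq:lower}.
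\end{proof}

\subsection{Ion Dissipation and Local Virial Law}
We can now prove \eqref{eq:keyintro}. It is essential that the constant does not depend on $K$.

\begin{lem}\label{lem:key}
There is a constant $C_4$ such that, if $\delta$ and $K\lambda_*$ are small enough, then for $s\leq t$,
\begin{equation}\label{eq:key}
\int_s^t\lambda^{-2}\,dt'\leq C_4\Lambda\big(\lambda(s)^{-2}+\lambda(t)^{-2}\big),\qquad\text{where }\Lambda=\max_{[s,t]}\lambda .
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $\nu>0$. We have $E(s)\leq\delta\omega(s)$ and $-E(t)\leq2M_c\,\omega(t)$. So \eqref{eq:Eint} and \eqref{eq:epsK} give
\begin{equation*}
2\nu\int_s^t\||\nabla|^{1/2}v\|^2\,dt'\leq C\big(\omega(s)+\omega(t)\big).
\end{equation*}
We conclude by \eqref{eq:lower} with $\mu=\frac12$, since $\lambda^{-2}\leq\Lambda\lambda^{-3}$.

Now let $\nu=0$, so that the solution is radial. Let $R=A\Lambda$, with $A\geq1$ to be chosen. In Appendix B we construct a localized virial $I_R$ such that
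\begin{gather}
|I_R|\leq2R\big(\|u\|\|\nabla u\|+\|n\|\|v\|\big),\label{eq:vir1}\\
\dot I_R\leq2E-\|v\|^2+\frac{C}{R^2}\|u\|^2+\frac CR\|u\|^3\|\nabla u\|+C\|\Gamma u\|\big(R\|\nabla u\|+\|u\|\big).\label{eq:vir2}
\end{gather}
Since $\gamma$ is nondecreasing, $\gamma(k)/k\leq\int_k^\infty\gamma(r)r^{-2}\,dr$. So \eqref{eq:conv} implies $\|\Gamma u\|\leq C\|u\|_{H^1}\leq C/\lambda$. On $[s,t]$ we have $A\lambda\leq R\leq AK\lambda_*$. By \eqref{eq:B1} and \eqref{eq:basic}, we obtain
\begin{equation*}
|I_R|\leq CA\Lambda\omega,\qquad\dot I_R\leq-\|v\|^2+\Big(2\delta+\frac CA+CAK\lambda_*\Big)\omega .
\end{equation*}
We integrate in time and use \eqref{eq:lower} with $\mu=0$, noting that $\lambda(t)^{-1}\leq\Lambda\omega(t)$. This gives
\begin{equation*}
\int_s^t\omega\,dt'\leq CA\Lambda\big(\omega(s)+\omega(t)\big)+C_3\Big(2\delta+\frac CA+CAK\lambda_*\Big)\int_s^t\omega\,dt' .
\end{equation*}
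Take $\delta\leq1/(12C_3)$ and $A=\max(1,6CC_3)$, and require $CC_3AK\lambda_*\leq1/6$. The last term is then absorbed by the left-hand side.
\end{proof}

\section{Proof of the Bootstrap}\label{sec:boot}

\begin{proof}[Proof of Proposition \ref{prp:boot}]
Fix $\delta$ as required in Lemmas \ref{lem:lower} and \ref{lem:key}, and so small that
\begin{equation}\label{eq:deltaconc}
(1-\delta)\sqrt{M_c+2\alpha-4\delta^2}-2\delta\geq\sqrt{M_c+\alpha}.
\end{equation}
Set
\begin{equation*}
L=2+C_1C_4,\qquad K=4L\sqrt{M_c/\alpha}.
\end{equation*}
Then take $\eps$ and $\lambda_*$ as required in the previous section. We will reduce $\lambda_*$ once more at the end.

We start with the energy. Since $E_0<0$, the first bound in \eqref{eq:improved} follows from \eqref{eq:Eint} with $s=0$ and from \eqref{eq:epsK}.

Next we exclude a bounce. Fix $t$, and let $\ell=\min_{[0,t]}\lambda$ be attained at the time $s$. Suppose first that $\lambda_0<L\ell$. Then $\max_{[0,t]}\omega\leq L^2\omega_0$. Since $C_2\eps L^2\leq\delta/2\leq\alpha/2$, estimates \eqref{eq:O} and \eqref{eq:Eint} give
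\begin{equation*}
-2M_c\,\omega(t)\leq E(t)\leq-\frac\alpha2\omega_0 .
\end{equation*}
Hence $\lambda(t)\leq2\sqrt{M_c/\alpha}\,\lambda_0\leq K\ell/2$.

Suppose now that $\lambda_0\geq L\ell$. We claim that $\lambda(t)<L\ell$, which is less than $K\ell/2$. If not, there are times $r_1<s<r_2$ in $[0,t]$ such that $\lambda(r_1)=\lambda(r_2)=L\ell$ and $\lambda\leq L\ell$ on $[r_1,r_2]$. By \eqref{eq:basic} and \eqref{eq:key},
\begin{equation*}
\frac2\ell\Big(1-\frac1L\Big)\leq\int_{r_1}^{r_2}\frac{|\dot\lambda|}{\lambda^2}\,dt'\leq C_1\int_{r_1}^{r_2}\lambda^{-2}\,dt'\leq\frac{2C_1C_4}{L\ell}.
\end{equation*}
This says that $L-1\leq C_1C_4$, contrary to our choice. The second bound in \eqref{eq:improved} is proved.

Finally, we estimate the time spent at each scale. Let $\ell_j=2^{-j}\lambda_0$ for $j\geq0$. Let $t_j$ be the first time in $[0,T_1)$ at which $\lambda=\ell_j$, with $t_j=T_1$ if there is none. Since $\lambda$ is bounded below on compact subsets of $[0,T_1)$, we have $t_j\to T_1$. On $[t_j,t_{j+1})$ we have $\ell_j/2\leq\lambda\leq K\ell_j$. For $t$ in this interval, \eqref{eq:key} gives
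\begin{equation*}
\frac{t-t_j}{K^2\ell_j^2}\leq C_4K\ell_j\cdot\frac5{\ell_j^2}.
\end{equation*}
Hence $t_{j+1}-t_j\leq5C_4K^3\ell_j$ whenever $t_j<T_1$. Summing over $j$, we find that $T_1<\infty$ and that $T_1-t\leq20C_4K^3\lambda(t)$. Moreover, since $g$ is nondecreasing,
\begin{equation*}
\int_0^{T_1}g(1/\lambda)\,dt\leq5C_4K^3\sum_{j\geq0}\ell_j\,g(2/\ell_j)\leq20C_4K^3\int_{2/\lambda_*}^\infty\frac{g(k)}{k^2}\,dk .
\end{equation*}
By \eqref{eq:conv}, the right-hand side is at most $\eps/2$ if $\lambda_*$ is small enough.
\end{proof}

The parameters are now fixed, and constants may depend on them.

\begin{proof}[Proof of Theorem \ref{thm:BU}]
If $T_1<T_{max}$, then $\omega(T_1)\geq K^{-2}\omega_0>0$. By \eqref{eq:improved} and continuity, \eqref{eq:B1}--\eqref{eq:B3} would hold beyond $T_1$. Therefore $T=T_{max}=T_1<\infty$.

By Proposition \ref{prp:local} and \eqref{eq:basic}, $\inf\lambda=0$, and then $\lambda(t)\to0$ as $t\to T$ by \eqref{eq:B2}. Together with $|\dot\lambda|\leq C_1$ and Proposition \ref{prp:boot}, this gives
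\begin{equation*}
c\,(T-t)\leq\lambda(t)\leq C_1(T-t).
\end{equation*}
The upper bounds in the theorem follow from \eqref{eq:basic}, and the lower bound for $n$ from $\|n\|^2\geq2M_c\omega$. Since $E\leq\delta\omega\leq\frac14\|n\|^2$ and
\begin{equation}\label{eq:Elow}
E\geq\frac12\|n\|^2-\|n\|\|u\|_{L^4}^2,
\end{equation}
we have $\|n\|\leq4\|u\|_{L^4}^2\leq C\|\nabla u\|$. This is the lower bound for $\nabla u$.

It remains to prove \eqref{eq:conc}. By Lemma \ref{lem:compact}, there are $\rho>0$ and points $x(t)$ such that $\psi(t)$ has $L^2$ norm at most $\delta$ outside the ball $B(t)$ of center $x(t)$ and radius $\rho\lambda(t)$. Let $\tau$ be as in the proof of Lemma \ref{lem:lower}, and let $t\leq t'\leq t+\tau\lambda(t)$. Note that $t'<T$. By \eqref{eq:slow}, $\|\psi(t')-\psi(t)\|\leq1/4$. Since $\delta\leq1/4$ and $\|\psi(t)\|=1$, the balls $B(t)$ and $B(t')$ must meet. Thus $|x(t')-x(t)|\leq3\rho\lambda(t)$.

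Consecutive intervals of this form exhaust $[t,T)$, and their lengths add up to $T-t$. Hence $|x(t')-x(t)|\leq3\rho(T-t)/\tau$ for all $t'\in[t,T)$. So $x(t)$ has a limit $x_*$, and $B(t)\subset\{|x-x_*|\leq C(T-t)\}$. Finally, by \eqref{eq:adiab} and \eqref{eq:deltaconc},
\begin{equation*}
\|u(t)\|_{L^2(B(t))}\geq(1-\delta)|a(t)|-\|w(t)\|\geq\sqrt{M_c+\alpha}.\qedhere
\end{equation*}
\end{proof}

\section{The case of strong damping}\label{sec:global}

We now prove the first half of Theorem \ref{thm:main}. The data are arbitrary smooth functions, and constants may depend on $M_0$.

\begin{proof}[Proof of global existence under \eqref{eq:div}]
Suppose that $T=T_{max}<\infty$. By \eqref{eq:mass}, the function $1+\|G^{1/2}u\|^2$ is integrable on $[0,T)$. Let $C_M$ be as in \eqref{eq:size}, and let $\eps=\min(1/2,M_c/40)/C_M$. By \eqref{eq:dE}, there is $t_*<T$ such that
\begin{equation}\label{eq:g1}
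E(t)\leq|E(t_*)|+\eps\max_{[t_*,t]}Y\qquad\text{for } t\in[t_*,T).
\end{equation}
Combining this with \eqref{eq:size}, we get
\begin{equation}\label{eq:g2}
\max_{[t_*,t]}Y\leq2C_M\Big(\max_{[t_*,t]}\omega+|E(t_*)|\Big).
\end{equation}
Since $Y$ is unbounded, so is $\omega$.

Let $k=2^j$ be so large that $k^2>\omega(t_*)$ and $k^2\geq\max(1,4/M_c)|E(t_*)|$. Let $s_j$ be the first time after $t_*$ at which $\omega=4k^2$, and let $r_j$ be the last time before $s_j$ at which $\omega=k^2$. Then $s_j\leq r_{j+1}$, so the intervals $J_j=(r_j,s_j)$ are disjoint. On $J_j$, estimates \eqref{eq:g1} and \eqref{eq:g2} give
\begin{equation*}
k^2\leq\omega\leq4k^2,\qquad Y\leq10C_Mk^2,\qquad E\leq\frac{M_c}2k^2 .
\end{equation*}
By \eqref{eq:domega}, $|\dot\omega|\leq Ck^3$ on $J_j$, and so
\begin{equation}\label{eq:g3}
|J_j|\geq c/k .
\end{equation}

We next show that a fixed mass lies at high frequencies during $J_j$. By Lemma \ref{lem:spec}, $\|n\|^2\geq2M_ck^2$, so $E\leq\frac14\|n\|^2$. Then \eqref{eq:Elow} gives $\|u\|_{L^4}^2\geq\frac14\|n\|\geq ck$. Write $u=u_<+u_>$, where $u_<$ is the Fourier projection on $\{|\xi|<\rho k\}$. By Bernstein's inequality and \eqref{eq:GN},
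\begin{equation*}
ck\leq2\|u_<\|_{L^4}^2+2\|u_>\|_{L^4}^2\leq C\rho k+Ck\|u_>\| .
\end{equation*}
For a small $\rho>0$, independent of $j$, we obtain $\|u_>\|\geq c$. Therefore $\|\Gamma^{1/2}u\|^2\geq c\,\gamma(\rho k)$ on $J_j$. By \eqref{eq:mass} and \eqref{eq:g3}, for some $j_0$,
\begin{equation*}
\frac{M_0}2\geq\sum_{j\geq j_0}\int_{J_j}\|\Gamma^{1/2}u\|^2\,dt\geq c\sum_{j\geq j_0}2^{-j}\gamma(\rho2^j)\geq c\rho\int_{\rho2^{j_0}}^\infty\frac{\gamma(k)}{k^2}\,dk .
\end{equation*}
This contradicts \eqref{eq:div}, and the proof of Theorem \ref{thm:main} is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:power}]
For $\beta<2$, condition \eqref{eq:hyp} holds with $\theta=\beta$ and Theorem \ref{thm:main} applies. Let $\beta\geq2$, so that $\gamma(k)\geq\eta(k^2-1)$, and suppose that $T=T_{max}<\infty$. By \eqref{eq:mass}, $\int_0^T\|\nabla u\|^2\,dt<\infty$.

Let $J=[t_*,t]\subset[0,T)$ and $Z=\max_J(\|n\|^2+\|v\|^2)^{1/2}$. By \eqref{eq:GN}, on $J$,
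\begin{equation*}
\frac12\frac{d}{dt}\|\nabla u\|^2+\eta\|\Delta u\|^2\leq\eta\|\nabla u\|^2+CZ\|\Delta u\|^{3/2}.
\end{equation*}
Young's inequality gives
\begin{equation}\label{eq:beta2}
\max_J\|\nabla u\|^2+\int_J\|\Delta u\|^2\,dt'\leq C(t_*)+C|J|Z^4,
\end{equation}
where $C(t_*)$ does not depend on $t$. The ion equations and $\|\nabla|u|^2\|\leq C\|\nabla u\|\|\Delta u\|^{1/2}$ yield
\begin{equation*}
Z\leq C(t_*)+C|J|^{1/4}\Big(\int_J\|\Delta u\|^2\,dt'\Big)^{1/4}\leq C(t_*)+C|J|^{1/2}Z .
\end{equation*}
If $t_*$ is close enough to $T$, then $Z$ is bounded independently of $t$. By \eqref{eq:beta2}, $Y$ is bounded, a contradiction.
\end{proof}

\begin{remark}\label{rem:mass}
If $M_0<M_c$, the solution is global under \eqref{eq:hyp} alone. Indeed, Lemma \ref{lem:spec} and \eqref{eq:size} give $(M_c-M_0)\omega\leq E$, hence $Y\leq CE$. Then \eqref{eq:dE}, \eqref{eq:mass} and Gronwall's lemma bound $E$ on finite intervals. On the other hand, under \eqref{eq:conv}, Theorem \ref{thm:BU} provides blow-up for every mass in $(M_c,2M_c)$.
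\end{remark}

\section{Appendix}

\subsection{Appendix A}
We prove Proposition \ref{prp:local}. We avoid the loss of a derivative by working with $\dot u$, as Ozawa and Tsutsumi \cite{OT92} did in the undamped case.

Let $P=-\Delta-\ii\Gamma$, so that the first equation reads $\ii\dot u=Pu+nu$. The semigroup $e^{-\ii tP}$ is contractive on each $H^m$, and $\|f\|_{H^{m+2}}\leq\|(1+P)f\|_{H^m}$. The linear ion equations also define a contraction semigroup on each $H^m$.

Fix an integer $m\geq2$ and $T\leq1$. Let $u$ lie in the ball of radius $\rho$ of $C([0,T],H^{m+2})\cap C^1([0,T],H^m)$, with $u(0)=u_0$. Solving the ion equations with the source $-\nabla|u|^2$ gives $(n,v)\in C([0,T],H^{m+1})$ and $\dot n\in C([0,T],H^m)$. As $H^m$ is an algebra, $f=nu$ satisfies $f(0)=n_0u_0$ and $\|\dot f\|_{H^m}\leq C(\rho)$.

Let $U$ solve $\ii\dot U=PU+f$ with $U(0)=u_0$. Then $\dot U$ solves the same equation with the source $\dot f$, and $(1+P)U=U+\ii\dot U-f$. Hence
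\begin{equation*}
\|U\|_{H^{m+2}}+\|\dot U\|_{H^m}\leq C\big(\|(1+P)u_0\|_{H^m}+\|n_0u_0\|_{H^m}\big)+CT\max_{[0,T]}\|\dot f\|_{H^m}.
\end{equation*}
Differences obey the same estimate with zero data. So $u\mapsto U$ is a contraction for suitable $\rho$ and $T$, which depend only on $\|(1+P)u_0\|_{H^m}$ and $\|(n_0,v_0)\|_{H^{m+1}}$. This gives a unique maximal solution for each $m\geq2$. Uniqueness and $O(2)$ invariance show that radial data give radial solutions.

We claim that such a solution can be continued past a finite time $T$ if $Y$ is bounded on $[0,T)$. Set
\begin{equation*}
X_j=2+\|\dot u\|_{H^j}+\|(n,v)\|_{H^{j+1}},\qquad0\leq j\leq m.
\end{equation*}
We use the equations
\begin{equation}\label{eq:ut}
\ii\d_t\dot u=P\dot u+n\dot u+\dot nu,\qquad(1+P)u=u+\ii\dot u-nu.
\end{equation}
The differential inequalities below are meant in integrated form, and are justified by a frequency cut-off.

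Since $\|nu\|\leq C\|n\|_{H^1}$, we have $\|u\|_{H^2}\leq CX_0$. As $n$ is real, the term $n\dot u$ does not contribute to the $L^2$ estimate for $\dot u$. Thus
\begin{equation*}
\dot X_0\leq\|\dot nu\|+C\||u|^2\|_{H^2}\leq C\|u\|_{L^\infty}X_0 .
\end{equation*}
The inequality of Brezis and Gallou\"et \cite{BG80} states that $\|u\|_{L^\infty}^2\leq C\log(2+\|u\|_{H^2})$ on bounded subsets of $H^1(\R^2)$. It follows that $X_0$ is bounded.

Let $j\geq1$, and assume that $X_{j-1}$ and $\|u\|_{H^{j+1}}$ are bounded. Then $nu$ is bounded in $H^j$, so $\|u\|_{H^{j+2}}\leq CX_j$ by \eqref{eq:ut}. We also have $\|\dot nu\|_{H^j}+\||u|^2\|_{H^{j+2}}\leq CX_j$. For $j\geq2$, the algebra property gives $\|n\dot u\|_{H^j}\leq CX_j$. For $j=1$, the only contribution of $n\dot u$ is
\begin{equation*}
\|\dot u\nabla n\|\leq C\big(\|\dot u\|\|\nabla\dot u\|\|\nabla n\|\|\Delta n\|\big)^{1/2}\leq CX_1 .
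\end{equation*}
In both cases $\dot X_j\leq CX_j$. By induction $X_m$ and $\|u\|_{H^{m+2}}$ are bounded, and so is $\|(1+P)u\|_{H^m}$. This proves the claim.

Consequently the maximal time does not depend on $m$, and $Y$ is unbounded if this time is finite. Smoothness in time follows from the equations, because $\gamma$ is polynomially bounded.

\subsection{Appendix B}
We prove \eqref{eq:vir1} and \eqref{eq:vir2} for radial solutions with $\nu=0$. For $\gamma=0$, this is Merle's virial identity \cite{Me96a}, localized in the manner of Ogawa and Tsutsumi \cite{OgT91}.

Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Define the radial weight $\varphi$ by $\varphi(0)=\varphi'(0)=0$ and $\varphi''(r)=\chi(r/R)$, where $r=|x|$. Then
\begin{equation*}
0\leq\varphi''\leq\frac{\varphi'}r\leq1,\qquad|\nabla\varphi|\leq2R,\qquad|\Delta^2\varphi|\leq CR^{-2},
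\end{equation*}
and $0\leq\Delta\varphi\leq2$, with $\Delta\varphi=2$ for $r\leq R$. We set
\begin{equation*}
I_R=\int\nabla\varphi\cdot\big(\Im(\bar u\nabla u)+nv\big)\,dx,
\end{equation*}
so that \eqref{eq:vir1} is clear. From \eqref{eq:main},
\begin{align*}
\d_t\Im(\bar u\nabla u)&=-2\nabla\cdot\Re(\nabla u\otimes\nabla\bar u)+\frac12\nabla\Delta|u|^2-|u|^2\nabla n-\Im\big(\overline{\Gamma u}\,\nabla u+\bar u\,\nabla\Gamma u\big),\\
\d_t(nv)&=-(\nabla\cdot v)v-\frac12\nabla(n^2)-n\nabla|u|^2 .
\end{align*}
Integrating by parts and using the radial symmetry, we obtain
\begin{align*}
\dot I_R={}&2\int\varphi''|\nabla u|^2\,dx-\frac12\int\Delta^2\varphi\,|u|^2\,dx+\int\Delta\varphi\Big(n|u|^2+\frac{n^2}2\Big)\,dx\\
&-\frac12\int\Big(\frac{\varphi'}r-\varphi''\Big)|v|^2\,dx-\Im\int\overline{\Gamma u}\,\big(2\nabla\varphi\cdot\nabla u+\Delta\varphi\,u\big)\,dx .
\end{align*}
The term containing $v$ is nonpositive. Since $n|u|^2+n^2/2\geq-|u|^4/2$, the third term is at most
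\begin{equation*}
\int\big(2n|u|^2+n^2\big)\,dx+\int_{r\geq R}|u|^4\,dx .
\end{equation*}
The radial bound $r|u(r)|^2\leq C\|u\|\|\nabla u\|$ controls the last integral by $CR^{-1}\|u\|^3\|\nabla u\|$. Finally,
\begin{equation*}
2\|\nabla u\|^2+\int\big(2n|u|^2+n^2\big)\,dx=2E-\|v\|^2,
\end{equation*}
and \eqref{eq:vir2} follows.

\end{document}
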